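\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rot}{rot}

\title[Invariant measures at every mass and momentum]{Invariant Measures for the Derivative NLS\\ at Every Mass and Momentum}
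\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We condition the Gibbs measure of the periodic derivative nonlinear Schr\"odinger equation on the mass, or on both the mass and the momentum, and prove that the resulting measure is invariant for every value of these quantities. We also determine exactly when it is finite. Writing $M=\int_0^{2\pi}|u|^2dx$, the measure at fixed mass is finite if and only if $M\le2\pi$. The measure at fixed mass and momentum $p$ is finite if and only if $M<4\pi$, or $M=4\pi$ and $p\ge0$. To obtain the flow at large mass we prove the equicontinuity conjecture of Killip, Ntekoume and Vi\c san on the circle.
\end{abstract}

\maketitle

\section{Introduction}

We study the derivative nonlinear Schr\"odinger equation (DNLS) on $\T=\R/2\pi\Z$,
\begin{equation}\label{dnls}
iu_t+u_{xx}=i\partial_x(|u|^2u),\qquad u(0)=u_0 .
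\end{equation}
Integrals over $\T$ are taken with respect to $dx/2\pi$. Writing $J(u)=\im\int\bar uu_x$, the conserved mass, momentum and energy are
\[
m(u)=\int|u|^2,\quad P(u)=\frac12\int|u|^4-J(u),\quad
E(u)=\int|u_x|^2-\frac32|u|^2\im(\bar uu_x)+\frac12|u|^6 .
\]
In this normalization the familiar mass thresholds $2\pi$ and $4\pi$ are $m=1$ and $m=2$.

Following the work of Lebowitz, Rose and Speer \cite{LRS} and Bourgain \cite{Bo} on NLS, Thomann and Tzvetkov \cite{TT} constructed a measure with formal density $e^{-E-m}$ and a small mass cutoff. Its invariance was proved by Nahmod, Oh, Rey-Bellet and Staffilani \cite{NORS} (see also \cite{NRSS}), and in a weak sense by Burq, Thomann and Tzvetkov \cite{BTT}. For NLS, Oh and Quastel \cite{OQ} conditioned the Gibbs measure on mass and momentum. Brereton \cite[Theorem 1.4]{Br} conditioned the DNLS measure on a sufficiently small mass and obtained almost sure global existence and invariance. He left the momentum free because of its quartic term. To our knowledge, all earlier results on this measure require small mass. For the focusing quintic NLS with a mass cutoff, the optimal threshold, including the endpoint, is due to Oh, Sosoe and Tolomeo \cite{OST}, and sharp tail estimates are in \cite{ZZZ}.

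On the deterministic side, $m$, $P$ and $E$ control the $H^1$ norm when $m<2$ \cite{Wu,MO}. Killip, Ntekoume and Vi\c san \cite{KNV} proved global well-posedness in $H^s$, $\frac16\le s<\frac12$, when $m<2$. They showed that this restriction would be removed by an equicontinuity conjecture, which was then proved on the line \cite{HKV}. On the circle, Bahouri and Perelman \cite{BP} recently proved global well-posedness in $H^1$ for every mass. That space has measure zero for the measures considered here.

\subsection{The measures}
Let $g_n$ be independent complex Gaussians with $\E|g_n|^2=1$, and let $\mu$ be the law of $\sum_n g_n\langle n\rangle^{-1}e^{inx}$. It is carried by $H^{1/2-}=\bigcap_{s<1/2}H^s(\T)$. Let $u_N=\Pi_Nu$ be the projection onto frequencies $|n|\le N$, and set
\[
f_N(u)=\frac32\int|u_N|^2\im(\bar u_N\partial_xu_N).
\]
For rough $u$ we define $f(u)$, $J(u)$ and $P(u)$ as the limits of $f_N(u)$, $J(u_N)$ and $P(u_N)$, when these exist. There is a unique weakly continuous family of finite measures $\mu_m$, carried by $\{m(u)=m\}$, with $\mu=\int_0^\infty\mu_m\,dm$; see \eqref{mum}. We put
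\[
d\rho=e^{f(u)-\frac12\int|u|^6}d\mu,\qquad d\rho_m=e^{f(u)-\frac12\int|u|^6}d\mu_m .
\]
Up to normalization, $\mu_m$ and $\rho_m$ are the measures of \cite{Br}. We regard all of these as Borel measures on $H^{2/5}(\T)$. A \emph{test function} is a bounded continuous function on $H^{2/5}(\T)$ with bounded support. Our main result is the following.

\begin{theorem}\label{main}
For every $m>0$ and $p\in\R$ there is a nonzero measure $\rho_{m,p}$, finite on bounded sets and carried by $\{u\in H^{1/2-}:m(u)=m,\ P(u)=p\}$, such that the following hold.
\begin{enumerate}
\item $\rho_m=\int_\R\rho_{m,p}\,dp$, and $(m,p)\mapsto\int F\,d\rho_{m,p}$ is continuous for every test function $F$. These properties determine the family $\rho_{m,p}$.
\item Every $u_0\in H^{1/2-}$ generates a global solution $\Phi_tu_0$ of \eqref{dnls}, which is the unique limit of smooth solutions. The measures $\rho_m$ and $\rho_{m,p}$ are invariant under $\Phi_t$ for all $m>0$ and $p,t\in\R$.
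\item $\rho_m$ is finite if and only if $m\le1$.
\item $\rho_{m,p}$ is finite if and only if $m<2$, or $m=2$ and $p\ge0$.
\end{enumerate}
\end{theorem}

Beyond these thresholds the Gibbs measures cannot be normalized, but invariant probability measures still exist.

\begin{corollary}\label{cor}
For every $m>0$ and $p\in\R$ there is an invariant probability measure equivalent to $\mu_m$, and one equivalent to $\rho_{m,p}$. In particular, almost every solution is recurrent in $H^{2/5}$.
\end{corollary}

The flow in Theorem \ref{main} comes from Theorem \ref{equi} below, which proves the conjecture of \cite{KNV} on the circle. Together with the results of that paper it gives a deterministic statement.

\begin{theorem}\label{gwp}
Equation \eqref{dnls} is globally well-posed in $H^s(\T)$ for $\frac16\le s<\frac12$, with no restriction on the mass. Bounded sets of data have orbits that are uniformly bounded in $H^s$.
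\end{theorem}

Section 2 describes the method. Sections 3 and 4 construct the measures, and Section 5 decides when they are finite. Section 6, which is independent of Sections 3--5, proves equicontinuity. Section 7 proves invariance and completes the proofs of the results above.

\subsection{Notation}
The constants $c,C>0$ may change from line to line and may depend on $m$ and $p$. We write $\|u\|_{\cF L^q}=\|\hat u\|_{\ell^q}$, and $X$ is the space with norm
\[
\|u\|_X=\sup_n\langle n\rangle^{19/20}|\hat u(n)|.
\]
Thus $X\subset H^s$ for $s<\frac9{20}$. For a given mass $m$ we set
\begin{gather*}
\cI(u)=\frac1{16}\int|u|^6,\qquad
\cJ_p(u)=\cI(u)-\frac1m\Big(p+\frac14\int|u|^4\Big)^2,\\
\fd(u)=\int\big||u|^2-m\big| .
\end{gather*}

\section{An overview of the argument}

In polar coordinates $u=re^{i\theta}$ we have
\[
E=\int r_x^2-\tfrac1{16}r^6+r^2\big(\theta_x-\tfrac34r^2\big)^2,\qquad
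P=-\int r^2\big(\theta_x-\tfrac34r^2\big)-\tfrac14\int r^4 .
\]
Given $r$ and the winding number, the phase is Gaussian and $P$ is an affine function of it. We can therefore fix $P$ and integrate out the phase exactly. Up to a theta function, this leaves the weight $e^{\cI}$ at fixed mass, and $e^{\cJ_p}$ at fixed mass and momentum. The use of a Cameron--Martin shift of the phase, conditionally on the modulus, goes back to \cite{NRSS}.

Next we use the accumulated mass $s(x)=\frac1{2\pi}\int_0^xr^2$ as the independent variable. With $\ell=2\sqrt2\,\pi$ and $R=r^2/\ell$,
\begin{equation}\label{quad}
\int r_x^2=\frac12\int_0^mR_s^2\,ds,\qquad
\cI=\frac{\pi^2}2\int_0^mR^2ds,\qquad
\cJ_0=\frac{\pi^2}2\int_0^m(R-\bar R)^2ds,
\end{equation}
where $\bar R$ is the mean of $R$. The problem has become quadratic. The thresholds $m=1$ and $m=2$ are the lengths at which the Dirichlet and the periodic Poincar\'e inequalities become critical. In probabilistic terms this substitution is Lamperti's time change \cite[Chapter XI]{RY}, and $R$ is a Bessel process. At the two endpoints, finiteness comes from the constraint $\int_0^mds/R=\ell$, which records the length of the circle.

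The equicontinuity argument of \cite{KNV} compares perturbation determinants, which detect the loss of mass to high frequencies only modulo $4\pi$. We remove this ambiguity with a rotation number, which is real-valued and conserved. A related use of Dirichlet eigenvalues appears in \cite{BP}. Finally, we prove invariance first for the commuting flows of \cite{KNV}, a strategy used for KdV in \cite{KMV}. As in \cite{NORS}, the truncated flows conserve the energy only approximately.

\section{The measure $\mu_m$ in polar coordinates}

Let $\B$ be the law of $v=\sum_{n\ne0}g_n|n|^{-1}e^{inx}$. This is a planar Brownian bridge minus its mean, where the Brownian motion $z$ satisfies $\E|z(x)-z(0)|^2=2\pi x$. Under $\mu$, the function $u=c+v$ has law $\pi^{-1}c_0e^{-m(u)}\,dc\,d\B(v)$, where $dc$ is Lebesgue measure on $\mathbb C$ and $c_0=\prod_{n\neq0}(1+n^{-2})$. Polar coordinates in $c$ give $\mu=\int_0^\infty\mu_m\,dm$, with
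\begin{equation}\label{mum}
\int F\,d\mu_m=c_0e^{-m}\int_{\{m(v)<m\}}\int_\T F\Big(v+e^{i\omega}\sqrt{m-m(v)}\Big)\,d\omega\,d\B(v).
\end{equation}
Since $m(v)$ has no atoms, this family is weakly continuous in $m$.

\begin{lemma}\label{basic}
Let $m>0$.
\begin{enumerate}
\item $\mu_m$-almost every $u$ lies in $X$ and in $C^s$ for all $s<\frac12$, and has no zeros.
\item $\mu_m(\fd\le\eps)\le C\eps^2$, with $C$ independent of $m$.
\item $\mu_m(\max|u|^2>A)\le Ce^{-cA^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regularity is clear from \eqref{mum}. Let $I$ be a half circle, and let $e$ be a smooth function supported off $I$ with $\|e\|_{H^1}=1$. Under $\mu$ we can write $u=ge+u'$, where $g$ is a standard complex Gaussian independent of $u'$. Then
\[
m(u)=\|e\|_{L^2}^2|g-g_*(u')|^2+m_*(u')
\]
for some functions $g_*,m_*$, so the density of $m(u)$ given $u'$ is at most $\|e\|_{L^2}^{-2}$. By weak continuity, the law of $u|_I$ under $\mu_m$ is at most a constant times its law under $\mu$, for every $m$. Since planar Brownian motion does not hit points, (1) follows.

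Now take disjoint arcs $I_1,I_2\subset I$. The same argument, with one function $e_j$ supported in each arc, shows that $(\int_{I_1}|u|^2,\int_{I_2}|u|^2)$ has a bounded density under $\mu$. If $\fd\le\eps$, this vector lies in a fixed square of side $2\eps$. This proves (2).

For (3), let $A$ be large and choose $N\sim A$ with $(2N+1)m\le A/4$. Then $\max|u_N|^2\le A/4$, so $\max|u|^2>A$ forces $\max|v-v_N|>\sqrt A/2$. The Gaussian process $v-v_N$ has variance at most $2/N$ and bounded expected maximum. Borell's inequality gives the result.
\end{proof}

Let $\xi$ be real white noise on $\T$ with $\E\langle\xi,a\rangle^2=\frac12\int a^2$, and let $\theta_0$ be an independent uniform angle. For a positive continuous function $r$, set
\begin{equation}\label{theta}
\theta(x)=\theta_0+2\pi\langle\xi,r^{-1}1_{[0,x]}\rangle,\qquad\tau=\int r^{-2}.
\end{equation}
We also write
\[
\gamma_\tau(y)=(\pi\tau)^{-1/2}e^{-y^2/\tau},\qquad\Theta(y,\tau)=\sum_{k\in\Z}\gamma_\tau(k-y).
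\]
The variable $\langle\xi,r^{-1}\rangle$ has density $\gamma_\tau$. Let $\cK(r,\cdot)$ be the law of $(\theta_0,\xi)$ conditioned on $\langle\xi,r^{-1}\rangle\in\Z$. Explicitly, we choose $k\in\Z$ with probability $\gamma_\tau(k)/\Theta(0,\tau)$, and add to $\xi$ the multiple of $r^{-1}$ that makes $\langle\xi,r^{-1}\rangle=k$.

\begin{proposition}\label{polar}
For every $m>0$, the limits $J(u)$ and $f(u)$ exist $\mu_m$-almost everywhere. Under $\mu_m$, the conditional law of $(u,J,f)$ given $|u|=r$ is the law of
\[
\big(re^{i\theta},\ \langle\xi,r\rangle,\ \tfrac32\langle\xi,r^3\rangle\big)
\]
under $\cK(r,\cdot)$.
\end{proposition}

\begin{proof}
We first prove this for $\mu$. The statement about $u$ is the skew product representation of planar Brownian motion \cite[Chapter V]{RY}, conditioned to return to its starting point. The factor $e^{-m(u)}$ depends only on $r$ and plays no role. For $h>0$ let
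\[
J^h(u)=\frac1h\im\int\overline{u(x)}\,u(x+h),\qquad
f^h(u)=\frac3{4h}\im\int\overline{u(x)}^{\,2}u(x+h)^2 .
\]
In polar coordinates these involve the sine of $\theta(x+h)-\theta(x)$, or of twice this increment. Since $\theta\in C^{2/5}$, replacing the sine by its argument makes an error $O(h^{1/5})$. What remains are Wiener integrals whose integrands converge uniformly. Hence $J^h\to J^*:=\langle\xi,r\rangle$ and $f^h\to f^*:=\frac32\langle\xi,r^3\rangle$ in probability. These are Gaussian polynomials of degree at most four, so they also converge in $L^2(\mu)$ \cite[Theorem 6.12]{Ja}.

Let $c_N(h)=\sum_{|n|>N}\langle n\rangle^{-2}\cos nh$. Wick's formula gives
\[
\E[J^h\mid u_N]=J^h(u_N),\qquad\E[f^h\mid u_N]=f^h(u_N)+3c_N(h)J^h(u_N).
\]
Letting $h\to0$, we get $\E[J^*\mid u_N]=J(u_N)$ and $\E[f^*\mid u_N]=f_N+3c_N(0)J(u_N)$. By martingale convergence, $J=J^*$ and $f=f^*$ almost surely.

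We now fix the mass. The quantity $J(u_N)$ does not depend on the zero mode $c$, and $f_N(v+c)$ is a polynomial in $(c,\bar c)$ of degree at most four. For almost every $v$ this polynomial converges for almost every $c$. It therefore converges for every $c$, and the limit is a polynomial. By \eqref{mum}, the law of $(u,J,f)$ under $\mu_m$ is well defined and weakly continuous in $m$.

The law described in the statement is also weakly continuous in $m$. This follows from \eqref{mum}, Lemma \ref{basic}(1), and the continuity in probability of Wiener integrals with respect to their integrands. Tested against any bounded continuous function, the two laws agree for almost every $m$, and hence for all $m$.
\end{proof}

\section{Construction of the measures $\rho_{m,p}$}

The following deterministic lemma is used here and again in Section 7.

\begin{lemma}\label{comm}
If $a\in H^1$ and $u\in X$, then
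\[
\|au\|_X\le C\|a\|_{H^1}\|u\|_X,\qquad
\|\Pi_N(au)-au_N\|_{\cF L^1}\le CN^{-9/20}\|a\|_{H^1}\|u\|_X .
\]
If $a=e^{i\phi}\in C^1(\T)$ with $\phi$ real, and $J(u)$ exists, then $J(au)=J(u)+\int\phi'|u|^2$.
\end{lemma}

\begin{proof}
In the sum $\sum_k\hat a(k)\hat u(n-k)$, use $\hat a\in\ell^1$ for $|k|\le|n|/2$ and Cauchy--Schwarz for $|k|>|n|/2$. This gives the first bound.

Let $d_N=\Pi_N(au)-au_N$. Then $\|d_N\|_{\cF L^1}\le\sum_k|\hat a(k)|\sum_n|\hat u(n)|$, where $n$ is restricted so that exactly one of $|n|$ and $|n+k|$ is at most $N$. The inner sum is at most $C|k|N^{-19/20}\|u\|_X$ if $|k|\le N/2$, and at most $C|k|^{1/20}\|u\|_X$ otherwise. Cauchy--Schwarz in $k$ gives the second bound.

Finally,
\[
J(\Pi_N(au))-J(au_N)=\im\int\overline{d_N}\,\partial_x\big(\Pi_N(au)+au_N\big).
\]
The last factor is $O(N^{1/20})$ in $\cF L^\infty$, so this tends to zero. Since $J(au_N)=J(u_N)+\int\phi'|u_N|^2$, the last claim follows.
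\end{proof}

Let $r$ be positive and nonconstant, and let $m=\int r^2$. By Cauchy--Schwarz,
\begin{equation}\label{tau}
\tau-\frac1m=\int\frac{(r^2-m)^2}{m^2r^2}\ge\frac{\fd(r)^2}{m^3}>0 .
\end{equation}
Put $y=p+\frac14\int r^4$ and
\begin{equation}\label{W}
W_p(r)=\frac{e^{\cJ_p(r)}}{\sqrt{\pi m}}\cdot\frac{\Theta\big(\frac34m-\frac ym,\ \tau-\frac1m\big)}{\Theta(0,\tau)} .
\end{equation}
We define a probability measure $\cK_p(r,\cdot)$ as follows. Choose $k\in\Z$ with probability proportional to $\gamma_{\tau-1/m}(k-\frac34m+\frac ym)$. Let $\xi'$ be white noise conditioned on
\begin{equation}\label{constraints}
\langle\xi',r\rangle=-y,\qquad\langle\xi',r^{-1}\rangle=k-\tfrac34m ,
\end{equation}
which amounts to adding a suitable combination of $r$ and $r^{-1}$ to an unconditioned noise. Then $\cK_p(r,\cdot)$ is the law of $re^{i\theta}$, where $\theta$ is given by \eqref{theta} with $\xi=\xi'+\frac34r^3$. We set
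\[
\rho_{m,p}=\int W_p(|u|)\,\cK_p(|u|,\cdot)\,d\mu_m(u).
\]

\begin{proposition}\label{construct}
The measures $\rho_{m,p}$ are nonzero, finite on bounded sets, carried by $\{u\in H^{1/2-}:m(u)=m,\ P(u)=p\}$, and satisfy Theorem \ref{main}(1). The measure $\rho_m$ is finite on bounded sets. For each $d_0>0$, the total masses satisfy
\begin{gather}
c\int e^{\cI}d\mu_m\le\|\rho_m\|\le\int e^{\cI}d\mu_m,\label{Zm}\\
c(d_0)\int_{\{\fd\ge d_0\}}e^{\cJ_p}d\mu_m\le\|\rho_{m,p}\|\le C\int(1+\fd^{-1})e^{\cJ_p}d\mu_m.\label{Zmp}
\end{gather}
\end{proposition}

\begin{proof}
By the Cameron--Martin formula, multiplying the law of white noise by $e^{\frac32\langle\xi,r^3\rangle-\frac12\int r^6}$ gives $e^{\cI(r)}$ times the law of $\xi'+\frac34r^3$, where $\xi'$ is white noise. In terms of $\xi'$, the momentum is $-\langle\xi',r\rangle-\frac14\int r^4$ and the winding number is $\langle\xi',r^{-1}\rangle+\frac34m$. They equal $p$ and $k$ exactly when \eqref{constraints} holds.

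The pair $(\langle\xi',r\rangle,\langle\xi',r^{-1}\rangle)$ has variances $m/2$ and $\tau/2$, and covariance $1/2$. Its density at the point \eqref{constraints} is
\[
\gamma_m(y)\,\gamma_{\tau-1/m}\big(k-\tfrac34m+\tfrac ym\big).
\]
Summing over $k$ and using Proposition \ref{polar}, we obtain $\rho_m=\int\rho_{m,p}\,dp$ and
\[
\int W_p(r)\,dp=e^{\cI(r)}\,\frac{\Theta(\frac34m,\tau)}{\Theta(0,\tau)} .
\]

The function $\Theta$ is the heat kernel of $\R/\Z$. It satisfies $0<\Theta(\cdot,\tau)\le\Theta(0,\tau)$ and $1\le\Theta(0,\tau)\le1+(\pi\tau)^{-1/2}$, and it is bounded below when $\tau$ is bounded below. With \eqref{tau}, this gives \eqref{Zm} and \eqref{Zmp}. Bounded sets of $H^{2/5}$ are bounded in $L^6$, and $\fd^{-1}$ is bounded in $L^{3/2}(\mu_m)$ by Lemma \ref{basic}(2). So both measures are finite on bounded sets.

Using the same underlying noise, we can couple a sample $u$ of $\cK_p(r,\cdot)$ with a sample $u^0$ of $\cK(r,\cdot)$ so that $u=e^{i\phi}u^0$, where $\phi'$ is a combination of $1$, $r^2$ and $r^{-2}$. Then $e^{i\phi}\in C^1(\T)$. Lemma \ref{comm} and Proposition \ref{polar} show that $u\in H^{1/2-}$ and $J(u)=\langle\xi,r\rangle$. Hence $P(u)=p$.

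It remains to prove continuity. Let $F$ be a test function and let $G(r,p)=W_p(r)\int F\,d\cK_p(r,\cdot)$. By Kolmogorov's criterion, for each $k$ the phase $\theta$ is continuous in probability, with values in $C^{9/20}$, as a function of $(r,p)$. Since $C^{9/20}\subset H^{2/5}$, the function $G$ is continuous in $p$ and in positive nonconstant $r\in C^{9/20}$. Also $|G|\le C(1+\fd^{-1})$, locally uniformly in $(m,p)$. Formula \eqref{mum}, Lemma \ref{basic} and uniform integrability now show that $\int G(|u|,p)\,d\mu_m$ is continuous in $(m,p)$. A continuous disintegration is unique, because it is the limit of its averages over small squares.
\end{proof}

\section{Finiteness of $\rho_m$ and $\rho_{m,p}$}

\subsection{The upper bound}

\begin{proposition}\label{upper}
If $m\le1$, then $\int e^{\cI}d\mu_m<\infty$. If $m<2$, or if $m=2$ and $p\ge0$, then $\int e^{\cJ_p}d\mu_m<\infty$.
\end{proposition}

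The first statement is a fixed mass counterpart of the theorem of \cite{OST}. The proof below is different and uses one elementary lemma.

\begin{lemma}\label{length}
Suppose $R=Y+\frac12L$ is positive and continuous on an interval of length $\delta$, and $L'=1/R$. Then $\osc L\le2\osc Y+3\sqrt\delta$ on this interval.
\end{lemma}

\begin{proof}
Let $t^*$ be the last time at which $R\le\sqrt\delta$, or the left endpoint if there is none. After $t^*$, the function $L$ increases by at most $\sqrt\delta$. Before $t^*$, the function $L=2(R-Y)$ increases by at most $2\sqrt\delta+2\osc Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Since $\cJ_p\le\cJ_0$ for $p\ge0$, there are four cases for the functional $\cF$ in the exponent:
\[
\begin{array}{ll}
\text{(I)}\ \ \cF=\cI,\ m<1, &\qquad\text{(I*)}\ \ \cF=\cI,\ m=1,\\[2pt]
\text{(II)}\ \ \cF=\cJ_p,\ m<2, &\qquad\text{(II*)}\ \ \cF=\cJ_0,\ m=2.
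\end{array}
\]
It suffices to show, for large dyadic $A$, that
\begin{equation}\label{goal}
\int_{\{A\le\max|u|^2<2A\}}e^{\cF}d\mu_m\le CA^Ce^{-cA^{1/3}} .
\end{equation}
In particular, we can afford to lose powers of $A$.

\smallskip\noindent\emph{Step 1: cutting the loop.}
Let $s(x)=\frac1{2\pi}\int_0^x|u|^2$. In the first three cases we impose the condition $|u(0)|^2\le2m$, which holds for at least half of the translates of $u$. In case (II*) we impose instead
\[
\re\zeta\le0,\qquad|\im\zeta|\le1,\qquad\text{where }\zeta=\int|u|^4e^{i\pi s(x)} .
\]
Translation by $x_0$ multiplies $\zeta$ by $e^{-i\pi s(x_0)}$, and $|\zeta|\le4A$. So this condition holds for a proportion at least $cA^{-2}$ of the translates. By translation invariance, imposing it costs a factor $CA^2$.

Let $\eps=A^{-10}$. At the cost of a further factor $C\eps^{-1}$, we fix a point $x_1\in[0,2\pi]$ from a grid of mesh $\eps$, and require $|s(x_1)-m/2|\le A\eps$. Let $G$ be the resulting set of loops of mass $m$, and let $G'$ be its open $8\eps$-neighborhood in $C([0,2\pi])$.

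Let $\mathbb W$ be the $\sigma$-finite law of planar Brownian motion on $[0,2\pi]$ whose starting point has Lebesgue distribution. Under $\mathbb W$ we have $z(x)=c+v(x)+c'x$, where $c$ has Lebesgue distribution, $v$ has law $\B$, $c'$ is a complex Gaussian, and the three are independent. If $u=v+c_*\in G$, $|c-c_*|<\eps$ and $|c'|<\eps$, then $z\in G'$ and $\cF(z)=\cF(u)+O(1)$. Averaging over these $(c,c')$ in \eqref{mum} gives
\begin{equation}\label{thick}
\int_Ge^{\cF}d\mu_m\le C\eps^{-4}\int_{G'}e^{\cF}d\mathbb W .
\end{equation}

\smallskip\noindent\emph{Step 2: the time change.}
Under $\mathbb W$, the point $z(x_1)$ has Lebesgue distribution. Given this point, the two arms $z(x_1\pm x)$ are independent Brownian motions, which we continue for all $x\ge0$. On each arm, use $t=\frac1{2\pi}\int_0^x|z(x_1\pm x')|^2dx'$ as time and put $R_\pm(t)=|z(x_1\pm x)|^2/\ell$. It\^o's formula gives
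\[
R_\pm(t)=R_0+B_\pm(t)+\tfrac12L_\pm(t),\qquad L_\pm(t)=\int_0^t\frac{dt'}{R_\pm}=\frac{\ell x}{2\pi},
\]
where $B_\pm$ are independent standard Brownian motions. The law of $R_0$ is a multiple of Lebesgue measure, and $R_0\le A$ on $G'$. So it suffices to prove a bound for each fixed $R_0\le A$.

Let $T=m/2$, and let $T_\pm$ be the times at which the arms reach the ends of $[0,2\pi]$. On $G'$ we have $|T_\pm-T|\le A^{-8}$, $\cF\le CA^2$, and $L_+(T_+)+L_-(T_-)=\ell$. The probability that $B_+$ or $B_-$ oscillates by more than $A^{-1}$ on $[T-A^{-8},T+A^{-8}]$ is at most $Ce^{-cA^6}$, so this event is negligible in \eqref{thick}. Outside it, Lemma \ref{length} shows that $L_\pm$ and $R_\pm$ oscillate by $O(A^{-1})$ on that interval. We may therefore replace $T_\pm$ by $T$.

Put $S=\frac12(R_++R_-)$, $D=\frac12(R_+-R_-)$ and $L=L_++L_-$. Since $8.8<\ell<8.9$, we are reduced to the event $\mathcal E$ on which the following hold on $[0,T]$:
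\begin{enumerate}
\item[(a)] $8\le L(T)\le9$, $\ A/10\le\max(\max R_+,\max R_-)\le A$, and $|D(T)|\le1$;
\item[(b)] in cases (I), (I*) and (II), $S(T)\le\frac12$;
\item[(c)] in case (II*), $\int_0^1S\cos\pi t\,dt\ge-1$ and $|\int_0^1D\sin\pi t\,dt|\le1$.
\end{enumerate}
As in \eqref{quad}, we have $\cF\le\cG(S,D)+C$, where
\[
\cG(S,D)=\begin{cases}\pi^2\int_0^T(S^2+D^2)\,dt&\text{in (I) and (I*)},\\[3pt]
\pi^2\int_0^T\big((S-\bar S)^2+D^2\big)\,dt+C|p|\bar S&\text{in (II) and (II*)}.\end{cases}
\]
Here $\bar S$ is the mean over $[0,T]$, and $p=0$ in (II*).

\smallskip\noindent\emph{Step 3: removing the critical mode.}
Let $h(t)=b\cos\pi t$ and $Y=S-h$. In cases (I) and (II) take $b=0$ and $\mathcal E_0=\mathcal E$. In the two critical cases, cover $\mathcal E$ by the events
\[
\mathcal E_b=\mathcal E\cap\Big\{\Big|\int_0^TY\cos\pi t\,dt\Big|\le2\Big\},\qquad b=0,1,\dots,\lfloor CA\rfloor .
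\]
Let $\mathcal Z=\exp\big(\int_0^Th'\,d(B_++B_-)-\int_0^Th'^2dt\big)$. We have $B_++B_-=2S-2R_0-\frac12L$ and $h''=-\pi^2h$. In the critical cases $\int h'^2=\pi^2\int h^2$, and in case (II*) also $\bar h=0$. Integration by parts therefore gives
\begin{gather*}
\cG(S,D)=\log\mathcal Z+\cG(Y,D)-\Gamma,\\
\Gamma=\frac{\pi b}2\int_0^T\sin\pi t\,dL(t)-2\pi b\sin(\pi T)S(T).
\end{gather*}
Under the probability measure $\mathbb Q$ with density $\mathcal Z$, the processes $\beta_\pm=B_\pm-h+h(0)$ are independent Brownian motions. So are $\beta_1=(\beta_++\beta_-)/\sqrt2$ and $\beta_2=(\beta_+-\beta_-)/\sqrt2$. We must bound $\E_{\mathbb Q}[e^{\cG(Y,D)-\Gamma};\mathcal E_b]$.

On $\mathcal E_b$ the functions $L_\pm$ are bounded. By (a) and (b), up to uniformly bounded errors,
\[
\sqrt2D=\beta_2-\tfrac tT\beta_2(T),\qquad\sqrt2(Y-\bar Y)=\beta_1-\bar\beta_1,\qquad\sqrt2Y=\beta_1-\beta_1(T),
\]
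where the last identity is not claimed in case (II*). The three Gaussian processes on the right have orthogonal expansions in the functions $\sin(k\pi t/T)$, $\cos(k\pi t/T)$ and $\cos((k-\frac12)\pi t/T)$, respectively, with $k\ge1$. A mode of frequency $\omega$ contributes $\frac12\pi^2\omega^{-2}$ times the square of a standard normal variable to $\cG(Y,D)$.

Every frequency that occurs is larger than $\pi$, except for $\cos\pi t$ in the two critical cases and $\sin\pi t$ in case (II*). The coefficients of these modes are bounded on $\mathcal E_b$, by the choice of $b$ and by (c). The linear term in case (II) is at most $C(1+\max|\beta_1|)$. Consequently there is $q>1$ such that
\[
\|e^{\cG(Y,D)}1_{\mathcal E_b}\|_{L^q(\mathbb Q)}\le C,
\]
uniformly in $A$, $b$ and $R_0$. By H\"older's inequality, \eqref{goal} will follow from
\begin{equation}\label{gain}
\|e^{-\Gamma}1_{\mathcal E_b}\|_{L^{q'}(\mathbb Q)}\le Ce^{-cA^{1/3}} .
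\end{equation}

\smallskip\noindent\emph{Step 4: using the length constraint.}
On $\mathcal E_b$ we have $\Gamma\ge-CA$. We may therefore discard the event that $\max|\beta_+|$ or $\max|\beta_-|$ exceeds $A/1000$, whose probability is at most $Ce^{-cA^2}$. Then all the values of $R_+-h$ and $R_--h$ lie in one interval of length $A/400$.

Since $L(T)\ge8$, one of $R_\pm$ takes a value below $1$. By (a), this forces $b\ge A/25$. In cases (I) and (II) this is impossible, and \eqref{gain} follows. In the critical cases, for $t\le\frac14$,
\[
R_\pm(t)\ge h(t)-h(T)-A/400\ge A/50 .
\]
Hence $L(T)-L(\frac14)\ge7$. In case (I*) this gives $\Gamma\ge\frac{7\pi b}{2\sqrt2}-\pi b\ge cA$, which proves \eqref{gain}.

In case (II*) we have $\Gamma\ge0$. Let $\delta=A^{-2/3}$, and discard the event that $\beta_+$ or $\beta_-$ oscillates by more than $\frac14$ on $[1-\delta,1]$. Its probability is at most $Ce^{-cA^{2/3}}$. On this interval $\osc h\le CA\delta^2=o(1)$, so Lemma \ref{length} gives $L(1)-L(1-\delta)\le2$. Thus $L(1-\delta)-L(\frac14)\ge5$, and $\Gamma\ge cb\delta\ge cA^{1/3}$. This proves \eqref{gain} in the last case.
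\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Let $\cF=\cI$ with $m>1$, or $\cF=\cJ_p$ with $m>2$, or $\cF=\cJ_p$ with $m=2$ and $p<0$. Then $\int_{\{\fd\ge d_0\}}e^{\cF}d\mu_m=\infty$ for some $d_0>0$.
\end{proposition}

\begin{proof}
Let $\phi$ be real, continuous and piecewise smooth on $\T$, with mean $\bar\phi$. In \eqref{mum}, put $v=\phi-\bar\phi+n$ and restrict to $\max|n|\le\eps$. By the Cameron--Martin formula, this replaces $d\B(v)$ by
\[
e^{-\Xi}\,d\B(n),\qquad\Xi=\int\phi'^2+2\re\int\phi'n' ,
\]
where the last integral is defined by integration by parts. We also use the small ball estimate for the Brownian bridge, $\B(\max|n|\le\eps)\ge ce^{-C\eps^{-2}}$. In each construction below, $u$ has a fixed positive amount of mass on an interval of length $O(1/\lambda)$, so that $\fd(u)\ge d_0$ for large $\lambda$.

We normalize integrals on $\R$ by $1/2\pi$ as well. The function $\sqrt{2\operatorname{sech}x}$ has mass $1$ and satisfies $\cI=\int\phi'^2$. The algebraic soliton $Q(x)=(4\lambda)^{1/2}(1+\lambda^2x^2)^{-1/2}$ satisfies
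\begin{equation}\label{Q}
\begin{gathered}
\int Q^2=2,\quad\int Q^4=4\lambda,\quad\int Q^6=12\lambda^2,\quad\int Q'^2=\frac{\lambda^2}4,\\
Q''=\frac\lambda2Q^3-\frac3{16}Q^5 .
\end{gathered}
\end{equation}

In the first two cases, let $\cF_0$ be $\cI$ or $\cJ_0$, respectively. Approximating a slightly larger multiple of $\sqrt{2\operatorname{sech}x}$, or $Q$ itself, we find a real $\phi_0\in C_c^\infty(\R)$ with $\int\phi_0^2<m$ and $\cF_0(\phi_0)>\int\phi_0'^2$. Take $\phi=\lambda^{1/2}\phi_0(\lambda x)$, and fix $\eps$ with $\|\phi_0\|_{L^2}+\eps<\sqrt m$. Then $m(v)<m$ and $u=\phi+O(1)$, so
\[
\cF(u)-\Xi=\lambda^2\Big(\cF_0(\phi_0)-\int\phi_0'^2\Big)+O(\lambda^{3/2}).
\]
Letting $\lambda\to\infty$ proves the claim.

Now let $m=2$ and $p<0$. Take $\eps=\lambda^{-1/3}$ and $\phi=(1-\eps^2)Q$ on $[-\pi,\pi]$. Restricting the integrals in \eqref{Q} to this interval changes each of them by $O(\lambda^{-1})$, and changes $\int Q^4$ by $O(\lambda^{-2})$. Since $\bar\phi=O(\lambda^{-1/2}\log\lambda)=o(\eps)$, we have $2\eps^2\le2-m(v)\le5\eps^2$ for large $\lambda$. Therefore $u=Q+\eta$, where $\eta=-\eps^2Q+O(\eps)$. Taylor expansion gives
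\begin{align*}
\int|u|^6&=12\lambda^2+6\int Q^5\re\eta+O(\lambda^{2/3}),\\
\int|u|^4&=4\lambda+4\int Q^3\re\eta+O(\lambda^{-1/3}),\qquad\int Q^3|\eta|=O(\lambda^{1/3}).
\end{align*}
By the differential equation for $Q$,
\[
\cJ_p(u)=\frac{\lambda^2}4-2\int Q''\re\eta-p\lambda+O(\lambda^{2/3}).
\]
On the other hand, $\eta'=-\eps^2Q'+n'$ and $|\int Q'n'|\le C\eps\lambda^{3/2}$, so
\[
\Xi=\int Q'^2+2\re\int Q'\eta'+O(\lambda^{2/3})=\frac{\lambda^2}4-2\int Q''\re\eta+O(\lambda^{2/3}).
\]
The small ball estimate also costs $O(\lambda^{2/3})$ in the exponent. The integral is therefore at least $c\exp(|p|\lambda-C\lambda^{2/3})$ for all large $\lambda$.
\end{proof}

\section{Equicontinuity of orbits}

In this section we use the variables of \cite{KNV}. The function
\begin{equation}\label{q}
q(t,x)=\sqrt{2\pi}\,u(4\pi^2t,-2\pi x),\qquad x\in\R/\Z,
\end{equation}
solves $iq_t+q''+i(|q|^2q)'=0$, and $M(q)=\int_0^1|q|^2=2\pi m(u)$. Frequencies are denoted by $\xi\in2\pi\Z$.

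\subsection{The perturbation determinant}
For $\kappa\ge1$, let
\begin{gather*}
\Lambda=(\kappa-\partial)^{-1/2}q(\kappa+\partial)^{-1/2},\qquad
\tilde\Lambda=(\kappa+\partial)^{-1/2}\bar q(\kappa-\partial)^{-1/2},\\
\mathcal T=i\kappa\Lambda\tilde\Lambda,\qquad a(\kappa;q)=\det(1-\mathcal T).
\end{gather*}
By \cite[Lemmas 2.1 and 2.2]{KNV},
\begin{gather}
\|\Lambda\|_{HS}^2=\|\tilde\Lambda\|_{HS}^2\le C\sum_\xi\log\Big(4+\frac{\xi^2}{\kappa^2}\Big)\frac{|\hat q(\xi)|^2}{\sqrt{4\kappa^2+\xi^2}},\label{HS}\\
\tr\mathcal T=\coth\frac\kappa2\sum_\xi\frac{i\kappa|\hat q(\xi)|^2}{2\kappa-i\xi}.\label{trace}
\end{gather}
The function $a$ is conserved by DNLS, and $a(\kappa;q)\to e^{-iM(q)/2}$ as $\kappa\to\infty$.

For smooth $q$, let $C_q^0$ be the connected component of $q$, in the $L^2$ topology, in the set of smooth $\tilde q$ with $a(\cdot;\tilde q)=a(\cdot;q)$. It contains the orbit of $q$. The mass is constant on $C_q^0$, because it is continuous and determined modulo $4\pi$. A bounded set in $L^2$ is \emph{equicontinuous} if $\sum_{|\xi|>K}|\hat q(\xi)|^2\to0$ uniformly on it as $K\to\infty$. The next theorem is \cite[Conjecture 1.2]{KNV} on the circle.

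\begin{theorem}\label{equi}
If $\mathcal Q\subset C^\infty(\R/\Z)$ is bounded and equicontinuous in $L^2$, then so is $\bigcup_{q\in\mathcal Q}C_q^0$.
\end{theorem}

We will work with the Kaup--Newell system \cite{KN}
\begin{equation}\label{lax}
\psi'=U\psi,\qquad U=\begin{pmatrix}\kappa&\sqrt\kappa\,q\\-i\sqrt\kappa\,\bar q&-\kappa\end{pmatrix}.
\end{equation}
Let $\cM(x)$ be its transfer matrix from $x$ to $x+1$, and let $\Delta(\kappa;q)=\tr\cM$. Then $\Delta$ is entire in $\kappa$, $\det\cM=1$, and $\cM'=[U,\cM]$. The variation of $\Delta$ is $\int_0^1\tr(\cM\,\delta U)$. We have the classical identity
\begin{equation}\label{hill}
a(\kappa;q)=\frac{\Delta(\kappa;q)-2}{2\cosh\kappa-2}.
\end{equation}
To check it, replace $q$ by $tq$ with $t$ small. On the diagonal, the off-diagonal entries of the periodic Green's function of $\partial-U$ are those of $(1-\cM)^{-1}$, and hence those of $\cM/(2-\Delta)$. So both sides of \eqref{hill} have logarithmic derivative $(\Delta-2)^{-1}\int\tr(\cM\,\partial_tU)$. They agree at $t=0$ and are entire in $t$. In particular, $\Delta(\kappa;\cdot)$ is constant on $C_q^0$ for every complex $\kappa$.

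\subsection{The rotation number}
Fix $K\ge1$ and let $\kappa=Ke^{i\varphi}$, $0\le\varphi\le\pi/2$. Solutions of \eqref{lax} satisfy
\begin{equation}\label{krein}
(|\psi_1|^2-|\psi_2|^2)'=2\re\kappa\,|\psi|^2+2\re\big(\sigma q\psi_2\bar\psi_1\big),\qquad
\sigma=\sqrt\kappa-i\overline{\sqrt\kappa},
\end{equation}
and
\begin{equation}\label{sigma}
|\sigma|=2\sqrt K\sin\Big(\frac\pi4-\frac\varphi2\Big)\le\sqrt{2/K}\,\re\kappa .
\end{equation}
A \emph{Floquet solution} with multiplier $\lambda$ is a nonzero solution with $\psi(x+1)=\lambda\psi(x)$.

At $\kappa=iK$ the quantity $|\psi_1|^2-|\psi_2|^2$ is constant. The transfer matrices therefore act on the closed disk $|\psi_2/\psi_1|\le1$. By Brouwer's theorem there is a Floquet solution with $|\psi_2|\le|\psi_1|$, and its first component never vanishes. Let $\rot_K(q)$ be the increase of $\arg\psi_1$ over one period.

\begin{lemma}\label{rot}
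The number $\rot_K(q)$ is well defined, continuous in $q\in L^2$, and constant on each $C_q^0$.
\end{lemma}

\begin{proof}
The fundamental matrix $\mathcal U(x)$ preserves $|\psi_1|^2-|\psi_2|^2$, so $|\mathcal U_{12}|<|\mathcal U_{11}|$. For a nonzero solution with $|\psi_2|\le|\psi_1|$, it follows that the increases of $\arg\psi_1$ and $\arg\mathcal U_{11}$ over $[0,n]$ differ by less than $\pi/2$. Dividing by $n$ shows that $\rot_K$ does not depend on the Floquet solution chosen.

If $q_n\to q$ in $L^2$, then normalized Floquet solutions with $|\psi_2|\le|\psi_1|$ converge uniformly, along subsequences, to such a solution for $q$. This gives continuity. Finally, $e^{i\rot_K}=\lambda/|\lambda|$, where $\lambda+\lambda^{-1}=\Delta(iK;q)$. So on the connected set $C_q^0$ the continuous function $\rot_K$ takes values in a discrete set.
\end{proof}

\subsection{Potentials with a frequency gap}
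Fix $M_0$, and let $\eta>0$ be small in terms of $M_0$. For $K\ge1/\eta$, write $q=q_{\rm lo}+q_{\rm mid}+q_{\rm hi}$, with frequencies in $|\xi|\le\eta K$, $\eta K<|\xi|\le K/\eta$ and $|\xi|>K/\eta$. Define the convex set
\[
\Omega_K=\{q\in L^2:M(q)\le M_0,\ \|q_{\rm mid}\|_{L^2}\le\eta\}.
\]
Constants in the rest of this section depend only on $M_0$.

\begin{lemma}\label{gap}
Let $q\in\Omega_K$ and $\kappa=Ke^{i\varphi}$ with $0\le\varphi<\pi/2$. Every Floquet solution satisfies
\[
\log|\lambda|\cdot\int_0^1|\lambda|^{-2x}\big(|\psi_1|^2-|\psi_2|^2\big)\,dx>0 .
\]
\end{lemma}

\begin{proof}
Let $\phi=|\lambda|^{-x}\psi$, normalized so that $\|\phi\|_{L^2(0,1)}=1$. Gronwall's inequality gives $|\log|\lambda||\le CK$. By \eqref{lax},
\[
\|\phi'\|_{L^2}\le CK+C\sqrt K\|\phi\|_{L^\infty},\qquad\|\phi\|_{L^\infty}^2\le1+2\|\phi'\|_{L^2}.
\]
Hence $\|\phi'\|_{L^2}\le CK$ and $\|\phi\|_{L^\infty}\le C\sqrt K$. The periodic function $F=\phi_2\bar\phi_1$ therefore satisfies $\|F\|_{L^1}\le1$, $\|F\|_{L^2}\le CK^{1/2}$ and $\|F'\|_{L^2}\le CK^{3/2}$. We pair these three bounds with
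\[
\|q_{\rm lo}\|_{L^\infty}\le C\sqrt{\eta K},\qquad\|q_{\rm mid}\|_{L^2}\le\eta,\qquad\|q_{\rm hi}\|_{\dot H^{-1}}\le C\eta/K,
\]
and obtain $|\int qF|\le C\sqrt{\eta K}\le\frac12\sqrt K$.

Now multiply \eqref{krein} by $|\lambda|^{-2x}$ and integrate over a period. By \eqref{sigma},
\[
\log|\lambda|\int_0^1\big(|\phi_1|^2-|\phi_2|^2\big)=\re\kappa+\re\Big(\sigma\int qF\Big)\ge\Big(1-\frac1{\sqrt2}\Big)\re\kappa>0 .\qedhere
\]
\end{proof}

In particular, no multiplier lies on the unit circle. So for $(\varphi,q)\in[0,\pi/2)\times\Omega_K$ there is exactly one multiplier $\lambda(\varphi,q)$ with $|\lambda|>1$, and it is continuous. Since the domain is convex, it has a unique continuous logarithm $w(\varphi,q)$ with $w(\varphi,0)=Ke^{i\varphi}$.

\begin{lemma}\label{branch}
If $q$ is smooth, $\tilde q\in C_q^0$, and both lie in $\Omega_K$, then $w(0,\tilde q)=w(0,q)$.
\end{lemma}

\begin{proof}
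We first show that, for every $q\in\Omega_K$,
\begin{equation}\label{limit}
\im w(\varphi,q)\to\rot_K(q)\qquad\text{as }\varphi\to\pi/2 .
\end{equation}
Let $\varphi_n\uparrow\pi/2$ and $t_n\to t$ in $[0,1]$. Along a subsequence, normalized Floquet solutions with multipliers $\lambda(\varphi_n,t_nq)$ converge to a Floquet solution for $tq$ at $\kappa=iK$. For the limit, $|\psi_1|^2-|\psi_2|^2$ is constant, and by Lemma \ref{gap} this constant is nonnegative.

It follows that the function $(\varphi,t)\mapsto\lambda(\varphi,tq)/|\lambda(\varphi,tq)|$ extends continuously to $[0,\pi/2]\times[0,1]$, with boundary values $e^{i\rot_K(tq)}$. Its continuous argument $\im w(\varphi,tq)$ then extends continuously as well. On the side $\varphi=\pi/2$, it differs from $\rot_K(tq)$ by a constant in $2\pi\Z$. At $t=0$ both equal $K$, which proves \eqref{limit}.

Since $q$ and $\tilde q$ have the same discriminant, $\lambda(\varphi,\tilde q)=\lambda(\varphi,q)$. So $w(\varphi,\tilde q)-w(\varphi,q)$ is a constant in $2\pi i\Z$. By \eqref{limit} and Lemma \ref{rot}, this constant is zero.
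\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Let $M_0=\sup_{\mathcal Q}M$, and take $\kappa=K$ and $q\in\Omega_K$. Using the $L^\infty$ bound for $q_{\rm lo}$ and \eqref{HS} for the other two parts, we see that $\Lambda$ and $\tilde\Lambda$ have operator norm at most $C\eta^{1/3}K^{-1/2}$. By \eqref{HS}, the trace norm of $\mathcal T$ is at most $C$. Hence the series $\alpha(K;q)=\sum_{j\ge1}j^{-1}\tr\mathcal T^j$ converges, $e^{-\alpha}=a$, and
\begin{equation}\label{alpha}
|\alpha-\tr\mathcal T|\le C\eta^{2/3}.
\end{equation}
With $w=w(0,q)$ we have $\Delta-2=e^w(1-e^{-w})^2$ and $\re w>0$. By \eqref{hill} and continuity along the segment $tq$,
\[
-\alpha(K;q)=w-K+2\log(1-e^{-w})-2\log(1-e^{-K}),
\]
with principal logarithms. In the situation of Lemma \ref{branch}, we conclude that $\alpha(K;\tilde q)=\alpha(K;q)$.

Let $\mathcal H(K;q)=\sum_\xi\frac{\xi^2}{4K^2+\xi^2}|\hat q(\xi)|^2$. By \eqref{trace}, $\im\tr\mathcal T=\frac12\coth\frac K2\,(M-\mathcal H)$. Since $M(\tilde q)=M(q)$, \eqref{alpha} gives
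\begin{equation}\label{tail}
\mathcal H(K;\tilde q)\le\mathcal H(K;q)+C\eta^{2/3}.
\end{equation}

By equicontinuity there is $K_0\ge1/\eta$ such that $\mathcal Q\subset\Omega_K$ and $\mathcal H(K;q)\le\eta$ for all $K\ge K_0$ and $q\in\mathcal Q$. Let $K_j=K_0\eta^{-2j}$ and $j_*=\lceil M_0\eta^{-2}\rceil$. The middle frequency ranges for the $K_j$ are disjoint. So each $\tilde q\in C_q^0$, with $q\in\mathcal Q$, lies in $\Omega_{K_j}$ for some $j\le j_*$. Since $\mathcal H$ decreases in $K$, \eqref{tail} gives $\mathcal H(K_{j_*};\tilde q)\le C\eta^{2/3}$. As $K_{j_*}$ does not depend on $\tilde q$ and $\eta$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Proof of invariance}

We identify $u$ and $q$ through \eqref{q}, and rescale time accordingly. For $\kappa\ge1$, on the open set $\mathcal O_\kappa=\{q\in L^2:a(\kappa;q)\ne0\}$, define
\[
H_\kappa(q)=-4\kappa\tanh\frac\kappa2\,\log|a(\kappa;q)|,\qquad
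V_\kappa(q)=\partial_x\frac{\delta H_\kappa}{\delta\bar q}.
\]
Let $\Phi_t^\kappa$ be the flow of $V_\kappa$. Killip, Ntekoume and Vi\c san prove the following for data of mass below $M_*$, the largest threshold below which the conclusion of Theorem \ref{equi} holds. We have shown that $M_*=\infty$ on the circle.

\begin{theorem}[{\cite[Theorem 1.5 and Sections 4--5]{KNV}}]\label{knv}
Let $\frac16\le s<\frac12$. Smooth data generate global smooth solutions, and the solution map extends to a continuous flow $\Phi_t$ on $H^s$. The union of the orbits starting in a bounded subset of $H^s$ is bounded in $H^s$. Each $q\in H^s$ lies in $\mathcal O_\kappa$ for large $\kappa$, and $\Phi_t^\kappa q\to\Phi_tq$ in $H^{s'}$ as $\kappa\to\infty$, for all $s'<s$ and $t\in\R$.
\end{theorem}

This proves Theorem \ref{gwp}. We next compare $\Phi_t^\kappa$ with the flow $\Phi_t^{\kappa,N}$ of $\Pi_NV_\kappa$ on the finite dimensional set $\mathcal O_\kappa\cap\Pi_NL^2$.

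\begin{lemma}\label{galerkin}
The flow $\Phi_t^{\kappa,N}$ is global and preserves Lebesgue measure and the mass. If $u\in X\cap\mathcal O_\kappa$ and $u^N(t)=\Phi_t^{\kappa,N}u_N$, then as $N\to\infty$ we have $u^N(t)\to\Phi_t^\kappa u$ in $H^{2/5}$, and
\[
E(u^N(t))-E(u_N)\to0,\qquad P(u^N(t))-P(u_N)\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{hill}, $V_\kappa$ is a linear combination of $\cM_{12}'/(\Delta-2)$ and the complex conjugate of $\cM_{21}'/(\Delta-2)$. Moreover,
\begin{align*}
\cM_{12}'&=2\kappa\cM_{12}-\sqrt\kappa\,q(\cM_{11}-\cM_{22}),\\
\cM_{21}'&=-2\kappa\cM_{21}-i\sqrt\kappa\,\bar q(\cM_{11}-\cM_{22}).
\end{align*}
The map $q\mapsto\cM\in H^1$ is bounded and Lipschitz on balls of $L^2$. Therefore
\begin{equation}\label{V}
V_\kappa(u)=v_1(u)\,u+v_2(u),
\end{equation}
where $v_1,v_2$ are bounded Lipschitz maps into $H^1$ on each set $\{m(u)\le C,\ |a|\ge c\}$.

The Hamiltonian flows of $m$, $P$ and $E$ are the first three flows of the Kaup--Newell hierarchy, and they preserve $\Delta$. By antisymmetry of the Poisson bracket, at smooth points of $\mathcal O_\kappa$ we have
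\begin{equation}\label{commute}
dm[V_\kappa]=dP[V_\kappa]=dE[V_\kappa]=0 .
\end{equation}

The truncated system has the form $\dot{\hat q}(\xi)=i\xi\,\partial H_\kappa/\partial\overline{\hat q(\xi)}$, so it is divergence free and conserves $H_\kappa$. It conserves the mass by \eqref{commute}. The full system also conserves these two quantities, so both flows are global. By \eqref{V} and Gronwall's inequality, $u^N(t)\to\Phi_t^\kappa u$ in $L^2$. By \eqref{V}, Lemma \ref{comm} and Gronwall's inequality, $u^N$ is bounded in $X$ on bounded time intervals, uniformly for large $N$. Interpolation gives convergence in $H^{2/5}$.

Write $\Pi_N^\perp=1-\Pi_N$. By \eqref{commute},
\[
\frac d{dt}E(u^N)=-dE(u^N)\big[\Pi_N^\perp V_\kappa(u^N)\big].
\]
By \eqref{V} and Lemma \ref{comm}, $\|\Pi_N^\perp V_\kappa(u^N)\|_{\cF L^1}\le CN^{-9/20}$. The gradient of $E$ is $-u_{xx}+3i|u|^2u_x+\frac32|u|^4u$, and its linear term does not contribute, by orthogonality. Since $\|u^N\|_{\cF L^1}+\|\partial_xu^N\|_{\cF L^\infty}\le CN^{1/20}$, the other terms are $O(N^{1/5})$ in $\cF L^\infty$. So $|\frac d{dt}E(u^N)|\le CN^{-1/4}$. The same argument applies to $P$, whose gradient is $iu_x+|u|^2u$.
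\end{proof}

To pass to the limit in the densities we use the large deviation bound \cite[Corollary 3.6]{Br}: for dyadic $N'\le N$,
\begin{equation}\label{chaos}
\mu(|f_N-f_{N'}|>\lambda)\le C\exp\big(-c(N')^{1/4}\lambda^{1/2}\big).
\end{equation}

\begin{lemma}\label{ui}
For each $R>0$, the functions $1_{\{\|u_N\|_{H^{2/5}}\le R\}}e^{f_N}$, with $N$ dyadic, are bounded in $L^2(\mu)$.
\end{lemma}

\begin{proof}
If $\|u_N\|_{H^{2/5}}\le R$ and $N'\le N$, then
\[
|f_{N'}|\le C\|u_{N'}\|_{\cF L^1}^2\|u_{N'}\|_{H^{1/2}}^2\le CR^4(N')^{2/5}.
\]
For large $\lambda$, let $N'\sim\lambda^{5/2}$ be the largest dyadic number for which the right side is at most $\lambda/2$. Then $f_N>\lambda$ forces $N>N'$ and $|f_N-f_{N'}|>\lambda/2$. By \eqref{chaos}, this has probability at most $Ce^{-c\lambda^{9/8}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The construction and part (1) are contained in Proposition \ref{construct}.

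Part (3) and the necessity in part (4) follow from \eqref{Zm}, \eqref{Zmp} and Propositions \ref{upper} and \ref{lower}. For the sufficiency in part (4), we must also control the factor $\fd^{-1}$ in \eqref{Zmp} on a set $\{\fd\le d_0\}$. On this set,
\[
\cJ_p\le\cI\le\tfrac12m^3+d_0\max|u|^4 .
\]
For small $d_0$, Lemma \ref{basic}(3) shows that the exponential of the right side lies in $L^3(\mu_m)$. Since $\fd^{-1}\in L^{3/2}(\mu_m)$, H\"older's inequality completes part (4).

The flow in part (2) is given by Theorem \ref{knv}, and it remains to prove invariance. Let $F\ge0$ be a test function, and let $\chi\ge0$ be continuous with compact support in $(0,\infty)\times\R$. Write $\chi[u]=\chi(m(u),P(u))$ and $\Psi_N=e^{f_N-\frac12\int|u_N|^6}$. Under $\Psi_N\,d\mu$, the projection $u_N$ has a density proportional to $e^{-E-m}$ with respect to Lebesgue measure. Changing variables by $\Phi_t^{\kappa,N}$ gives
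\[
\int F(u_N)\chi[u_N]\Psi_N\,d\mu\ge\int_{\{u_N\in\mathcal O_\kappa\}}F(u^N(t))\,\chi[u^N(t)]\,e^{E(u_N)-E(u^N(t))}\,\Psi_N\,d\mu .
\]
Let $N\to\infty$ through dyadic values. By Lemma \ref{ui}, the left side converges to $\int F\chi\,d\rho$. On the right side we apply Lemma \ref{galerkin} and Fatou's lemma, and obtain
\[
\int F\chi\,d\rho\ge\int_{\mathcal O_\kappa}(F\circ\Phi_t^\kappa)\,\chi\,d\rho .
\]
Now let $\kappa\to\infty$. Theorem \ref{knv} and Fatou's lemma give $\int F\chi\,d\rho\ge\int(F\circ\Phi_t)\chi\,d\rho$.

By Theorem \ref{knv}, $F\circ\Phi_t$ is again a test function. Applying the last inequality to it, with $-t$ in place of $t$, shows that equality holds. By part (1), this means that
\[
\iint\chi(m,p)\Big(\int F\circ\Phi_t\,d\rho_{m,p}-\int F\,d\rho_{m,p}\Big)\,dm\,dp=0 .
\]
The expression in parentheses is continuous in $(m,p)$ and $\chi$ is arbitrary, so it vanishes for every $(m,p)$. Test functions determine measures that are finite on bounded sets. Hence each $\rho_{m,p}$ is invariant, and integrating in $p$ shows that each $\rho_m$ is invariant.
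\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\nu$ be $\rho_m$ or $\rho_{m,p}$. The closed sets
\[
\Sigma_k=\Big\{u:\sup_{t\in\R}\|\Phi_tu\|_{H^{2/5}}\le k\Big\}
\]
are invariant and bounded, and by Theorem \ref{knv} they cover $H^{2/5}$. The function $\sum_k2^{-k}(1+\nu(\Sigma_k))^{-1}1_{\Sigma_k}$ is therefore positive, invariant and $\nu$-integrable. Multiplying $\nu$ by it and normalizing gives an invariant probability measure equivalent to $\nu$. Since $\rho_m$ is equivalent to $\mu_m$, this proves the first assertion. The second is Poincar\'e's recurrence theorem.
\end{proof}

\end{document}
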